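\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theo}{Theorem}
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ch}{\operatorname{\mathsf{ch}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
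\newcommand{\Wh}{\operatorname{Wh}}

\begin{document}
\title[Irreducible representations of $\mathfrak{gl}(m|n)$]{Irreducible representations of general linear Lie superalgebra $\mathfrak{gl}(m|n)$ with arbitrary $p$-character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the dimensions and characters of all irreducible representations of $\mathfrak{gl}(m|n)$, with arbitrary $p$-character, over an algebraically closed field of large characteristic $p$. The answer is given by a canonical basis attached to a framed cyclic quiver and is computed by an explicit algorithm of Kazhdan--Lusztig type.
\end{abstract}
\maketitle

\section*{Introduction}

A basic task of modular representation theory is to find the dimensions and characters of irreducible modules. An irreducible module over a reductive Lie algebra in characteristic $p$ has a $p$-character $\chi$, and the problem reduces to nilpotent $\chi$. For $\chi=0$ and large $p$ its solution was completed by Andersen, Jantzen and Soergel in \cite{ajs}. For general nilpotent $\chi$, Lusztig conjectured in \cite{lu} an answer in terms of canonical bases. This conjecture was proved for large $p$ by Bezrukavnikov and Mirkovi\'c in \cite{bm}, and dimension formulas were derived by Bezrukavnikov and Losev in \cite{bl}.

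In this paper we solve the same problem for the Lie superalgebra $\fg=\mathfrak{gl}(m|n)$ over an algebraically closed field $K$ of large characteristic $p$, for all $p$-characters.

By \cite{wz} it is again enough to treat nilpotent $\chi$. Let $l_1\leq\dots\leq l_r$ be the sizes of its Jordan blocks. Put $\varepsilon_i=1$ if the $i$-th block belongs to $\mathfrak{gl}(m)$ and $\varepsilon_i=-1$ if it belongs to $\mathfrak{gl}(n)$. Write $i\sim i'$ if $(l_i,\varepsilon_i)=(l_{i'},\varepsilon_{i'})$. Characters are taken with respect to a maximal torus of the centralizer of $\chi$, with coordinates $t_1,\dots,t_r$. Up to parity, every irreducible supermodule with $p$-character $\chi$ is a highest weight supermodule $L_\chi(w+\kappa)$. Here $\kappa$ is a fixed weight, and $w=(w_{ij})_{1\leq i\leq r,\,1\leq j\leq l_i}$ is a tuple of integers which matter only modulo $p$. Setting $N=(m+n)^3$, we may therefore assume that
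\begin{equation}\label{box}
0\leq w_{ij}-3N(r+1-i)p<p .
\end{equation}
Define an $r$-tuple $\bd(w)$ of elements of $\mathbb N[\ZZ/p]$ by
\begin{equation}\label{dw}
\bd(w)_i=\sum_{j=1}^{l_i}\ \sum_{a=0}^{w_{ij}-1}[s_{ij}+\varepsilon_ia],\qquad s_{ij}=-\sum_{i'<i,\ l_{i'}\geq j}\varepsilon_{i'} .
\end{equation}
For any such $r$-tuple $\bd$, let $|\bd|\in\mathbb N^r$ list the sizes of its entries. In Section \ref{s5} we define Laurent polynomials $P_{\bd,\be}(q)$. They are multiplicities of intersection cohomology complexes on the space of framed representations of a cyclic quiver, and they are computed by an explicit recursion. The weight $\kappa$ and the induced supermodule $Z$ below are defined in Section \ref{s1}, where $\ch Z$ is given by a product formula.

\begin{theo}\label{main}
There is $p_0=p_0(m,n)$ such that for all $p\geq p_0$, all nilpotent $\chi$ and all $w$ satisfying \eqref{box},
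\[
\ch L_\chi(w+\kappa)=\ch Z\cdot\Big[\prod_{i<i',\ i\sim i'}(1-t_i^{-p}t_{i'}^{p})\ \sum_{\bd}P_{\bd,\bd(w)}(1)\,t^{|\bd|}\Big].
\]
The sum is over the $r$-tuples $\bd$ with $\sum_i\bd_i=\sum_i\bd(w)_i$, and the brackets retain the monomials $t^{|\bd(w)|+\mu}$ with $\sum_i i\mu_i<Np$.
\end{theo}

For every odd $p$ we also express the characters of certain irreducible equivariant supermodules through the same sheaves with coefficients in $K$ (Theorem \ref{allp}). We do not estimate $p_0$. The examples of \cite{wi} indicate that it cannot be small.

In characteristic zero, finite-dimensional irreducible characters of $\fg$ were found by Serganova \cite{se} and Brundan \cite{br}. The counterpart of our problem there concerns finite $W$-superalgebras and was recently solved by Cheng and Wang \cite{cw2}. In characteristic $p$, polynomial representations of $GL(m|n)$ were studied in \cite{do,bku}. Marko and Zubkov \cite{mz} proved the linkage principle, which restricts the composition factors of baby Verma supermodules for $\chi=0$. For general $\chi$, Wang and Zhao \cite{wz} proved the Kac--Weisfeiler divisibility of dimensions, Zhao \cite{zh} treated typical blocks, and Shu \cite{shu} studied the maximal dimension. We know of no earlier general formula for atypical supermodules with nonzero nilpotent $\chi$.

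We do not use \cite{ajs} or \cite{bm}, but we borrow several known ideas. The tensor space and its permutation modules superize the higher level Schur--Weyl duality of Brundan and Kleshchev \cite{bk1}. Our category $\cS$ is a version, with strands of two parities, of the quiver Schur algebras of \cite{sw,ms}. We define it by divisibility conditions in the spirit of \cite{gkv} and grade it as in \cite{bk2}. The use of the cyclic quiver goes back to Lusztig, Ginzburg and Ariki (see \cite{ar}), and equivariant irreducible modules play a similar role in \cite{bl}. The uniformity in $p$ is akin to runner removal \cite{jm}.

The first section fixes notation. In the second section we prove a double centralizer theorem for $U_\chi(\fg)$ and a degenerate affine Hecke algebra, and in the third we describe the resulting Hecke modules. The fourth and fifth sections introduce the category $\cS$ and its canonical basis. In the sixth section we show that $\cS$ controls irreducible supermodules for all odd $p$. The quiver has $p$ vertices, so no general spreading argument allows us to replace the coefficient field $K$ by $\QQ$. The seventh section does this by showing that only finitely many rings occur as $p$ varies. The last section proves Theorem \ref{main}.

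\section{Reduced enveloping superalgebras}\label{s1}

In this section we parametrize irreducible supermodules and compare them with equivariant ones.

Let $p>2$, let $V$ be a superspace of dimension $m|n$, and let $\fg=\mathfrak{gl}(V)$. For $\chi\in\fg_0^*$, extended by zero to $\fg$, let $U_\chi(\fg)$ be the quotient of $U(\fg)$ by the central elements $\xi^p-\xi^{[p]}-\chi(\xi)^p$, $\xi\in\fg_0$. By \cite{wz}, \S 5, parabolic induction from the centralizer of the semisimple part $\chi_s$ is an equivalence between the categories of supermodules with $p$-character $\chi$. This centralizer is a sum of general linear superalgebras, and a twist by a one-dimensional supermodule removes $\chi_s$. Thus we assume that $\chi(\xi)=\operatorname{str}(e\xi)$ with $e\in\fg_0$ nilpotent.

Choose a homogeneous basis $v_{ij}$ of $V$, where $1\leq i\leq r$ and $1\leq j\leq l_i$, with $ev_{ij}=v_{i,j-1}$ and $v_{i0}=0$. We call $i$ the \emph{row} and $j$ the \emph{column} of $v_{ij}$. Put $l=l_r$, let $V_j$ be the span of column $j$, and set
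\[
\fp=\bigoplus_{j\leq j'}\Hom(V_{j'},V_j),\quad \fn=\bigoplus_{j<j'}\Hom(V_{j'},V_j),\quad \fm=\bigoplus_{j>j'}\Hom(V_{j'},V_j).
\]
Then $\chi$ vanishes on $\fp$ and defines the unique simple module of the local algebra $U_\chi(\fm)$. Let $P$ be the parabolic supersubgroup with Lie superalgebra $\fp$. Since $V_1+\dots+V_j=\ker e^j$, the centralizer $\fg_e$ lies in $\fp$. Its dimension is $\sum_j(\dim V_j)^2=\dim\fp-\dim\fn$, whence
\begin{equation}\label{rich}
[\fp,e]=\fn .
\end{equation}

Let $C$ be the group of invertible even elements of $\fg_e$. Its reductive part is a product of general linear groups, one for each class of $\sim$. Let $T$ be the diagonal torus of $GL(V)$ and $T_0=T\cap C$. The coordinate $t_i$ of $T_0$ scales row $i$. The \emph{depth} of a weight $t^\mu$ is $\sum_i i\mu_i$. The \emph{top} of a $T_0$-graded space is the sum of its weight spaces of least depth.

Let $\fl$ be the centralizer of $T_0$ in $\fg$, let $\fu$ be the sum of the weight spaces of negative depth in $\fg$, and let $\fb=(\fl\cap\fp)\oplus\fu$. This is a Borel supersubalgebra on which $\chi$ vanishes. For $\nu\in X(T)$, the supermodule $Z_\chi(\nu)=U_\chi(\fg)\otimes_{U_0(\fb)}K_\nu$ is $T_0$-graded. Its top is a baby Verma module over $\fl=\bigoplus\mathfrak{gl}(l_i)$ with regular nilpotent $p$-character, hence is simple (\cite{ja}, \S 10). Therefore $Z_\chi(\nu)$ has a unique simple graded quotient $L_\chi(\nu)$. As in \cite{ja}, \S 11, these quotients remain simple when all gradings are forgotten, and they exhaust the irreducible supermodules up to parity. By the Poincar\'e--Birkhoff--Witt theorem,
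\begin{equation}\label{spread}
\text{the depths of two weights of $L_\chi(\nu)$ differ by less than $Np$.}
\end{equation}

A $U_\chi(\fg)$-supermodule is \emph{equivariant} if $C$ acts on it rationally by even operators, compatibly with the adjoint action on $\fg$, and the two actions of $Lie(C)$ agree. An example is $\Ind M=U_\chi(\fg)\otimes_{U_0(\fp)}M$ for a $P$-supermodule $M$. Put
\[
\vartheta_j=\sum_{j'<j}\operatorname{sdim}V_{j'},\qquad \vartheta=\sum_j\vartheta_j\operatorname{str}_{V_j},\qquad Z=\Ind K_\vartheta .
\]
For a root $\beta$, let $p_\beta=p$ if $\beta$ is even and $p_\beta=2$ if it is odd. Restricting weights to $T_0$, we have
\[
\ch Z=t^\vartheta\prod_{\beta\text{ in }\fm}\big(1+t^\beta+\dots+t^{(p_\beta-1)\beta}\big).
\]
Finally, define $\kappa=\vartheta+\sum(p_\beta-1)\beta\in X(T)$, where $\beta$ runs over the roots of $\fm\cap\fu$.

\begin{lm}\label{top}
Let $M$ be a $P$-supermodule whose top has a single $T$-weight $w$. Then the top of $\Ind(M\otimes K_\vartheta)$ is, as an $\fl$-module, a sum of copies of the top of $Z_\chi(w+\kappa)$.
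\end{lm}
\begin{proof}
Let $M^+$ be the top of $M\otimes K_\vartheta$. It is stable under $\fb\cap\fp$. The $\fb$-module $U_0(\fb)\otimes_{U_0(\fb\cap\fp)}M^+=U_0(\fm\cap\fu)\otimes M^+$ is $T$-graded, and its top has the single $T$-weight $w+\kappa$. Hence this top consists of $\fb$-eigenvectors. It freely generates the top of $\Ind(M\otimes K_\vartheta)$ over $U_\chi(\fm\cap\fl)$.
\end{proof}

\begin{lm}\label{cliff}
Let $\mathbb L$ be an equivariant supermodule which is simple as a $(U_\chi(\fg),C)$-module. Then $\mathbb L\simeq L\otimes Y^{(1)}$, where $L$ is equivariant and simple over $U_\chi(\fg)$, and $Y^{(1)}$ is the Frobenius twist of a simple module over the reductive part of $C$.
\end{lm}
\begin{proof}
Since $C$ is connected, it fixes the class of every simple $U_\chi(\fg)$-module. Thus $\mathbb L$ is a sum of copies of one simple module $L$, and $C$ acts on $L$ projectively. The corresponding central extension of $C$ by $\mathbb G_m$ is a trivial torsor, because $C$ is open in a vector space. An invertible function on a connected group with value $1$ at the identity is a character, so the extension splits. Now $\Hom_\fg(L,\mathbb L)$ is a simple $C$-module on which $Lie(C)$ acts by scalars. By Steinberg's tensor product theorem it is the product of a character and a Frobenius twist. We absorb the character into $L$.
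\end{proof}

\section{A double centralizer theorem}

In this section we pass from equivariant supermodules to modules over a Schur algebra.

The degenerate affine Hecke algebra $H_d$ is generated by $S_d$ and commuting elements $x_1,\dots,x_d$, subject to $x_{a+1}=s_ax_as_a+s_a$ and $s_ax_b=x_bs_a$ for $b\neq a,a+1$. We identify left and right modules by the anti-involution fixing all $s_a$ and $x_a$. For any $\fg$-supermodule $M$, the algebra $H_d$ acts on $V^{\otimes d}\otimes M$ by $\fg$-endomorphisms. The group $S_d$ acts by signed permutations, and $x_1$ acts by the Casimir tensor of the supertrace form on $M$ and the first copy of $V$.

Put $X=V^{\otimes d}\otimes Z=\Ind(V^{\otimes d}\otimes K_\vartheta)$. Let $A\subseteq\End_K(X)$ be the algebra generated by $\fg$ and $C$. It contains the parity operator, so we treat it as an ordinary algebra. Let $\Wh M$ denote the quotient of $M$ by the images of all $\xi-\chi(\xi)$, $\xi\in\fm$. Then $\Wh\Ind M=M$. In particular, $\Wh X=V^{\otimes d}$ is an $H_d$-module. Set $S=\End_{H_d}(V^{\otimes d})$.

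\begin{pr}\label{dc}
We have $A=\End_{H_d}(X)$. Every $A$-module is free over $U_\chi(\fm)$, and $\Wh$ is an equivalence from $A$-modules to $S$-modules.
\end{pr}
\begin{proof}
Let $\tilde Z_i$ be the Poincar\'e--Birkhoff--Witt filtration of $U(\fg)\otimes_{U(\fp)}K_\vartheta$. Let $Z_\hbar$ be the quotient of $\bigoplus_i\hbar^i\tilde Z_i$ by the images of all $\hbar^p(\xi^p-\xi^{[p]})-\chi(\xi)^p$, $\xi\in\fg_0$. It is free over $K[\hbar]$ of rank $\dim Z$. On $X_\hbar=V^{\otimes d}\otimes Z_\hbar$, the operators from $\hbar\fg$, $\fp$ and $C$ commute with $S_d$ and $\hbar x_1$. On the fibre $\hbar=a$, let $A(a)$ be generated by the first family and let $A'(a)$ be the commutant of the second. The cocharacter defining the grading by columns rescales $\chi$ and normalizes $C$. Hence all fibres with $a\neq0$ are isomorphic, and semicontinuity gives
\[
\dim A(0)\leq\dim A\leq\dim\End_{H_d}(X)\leq\dim A'(0).
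\]
We show that $A(0)=A'(0)$.

The fibre of $Z_\hbar$ at zero is the coordinate superalgebra $\cB$ of the first Frobenius neighbourhood of $e$ in $\fn=(\fg/\fp)^*$. It is a tensor product of a truncated polynomial algebra and an exterior algebra. The operators from $\hbar\fg$ generate $1\otimes\cB$. Up to a scalar summand, $\xi\in\fp$ acts on $\cB$ by a superderivation $D_\xi$, whose value at $e$ is $\pm[\xi,e]$. The operator $\hbar x_1$ becomes the tautological element $\tau\in(\fn\otimes\cB)_0$, acting on the first copy of $V$. Using \eqref{rich} modulo successive powers of the maximal ideal of $\cB$, we find $y\in P(\cB)$, congruent to $1$, with $\tau=yey^{-1}$. Conjugate all operators by $y^{\otimes d}$. Then
\[
A'(0)=\Gamma\otimes\End_K(\cB),\qquad \Gamma=(\fg_e^{\otimes d})^{S_d},
\]
and $\xi\in\fp$ acts as $D_\xi$ plus the diagonal action of an element of $\fg_e\otimes\cB$.

By \eqref{rich} and Nakayama's lemma, the map $\cB\otimes\fp\to\operatorname{Der}\cB$ is onto, and its kernel specializes to $\fg_e$. It follows that $A(0)$ contains the diagonal action of $\fg_e\otimes\cB$, and therefore also $\operatorname{Der}\cB$. Since $\cB$ and $\operatorname{Der}\cB$ generate $\End_K(\cB)$, we get $A(0)=\Gamma'\otimes\End_K(\cB)$, where $\Gamma'\subseteq\Gamma$ contains the image of $U(\fg_e)$. Applying $c\in C$ to $V^{\otimes d}\otimes1$ and evaluating at $e$ shows that $c^{\otimes d}\in\Gamma'$. A linear form on $\Gamma$ is a polynomial function of degree $d$ on the superspace $\fg_e$. If it kills $\Gamma'$, then it vanishes on $C$ together with all its iterated derivatives along $\fg_e$. Induction on the degree in the odd coordinates shows that it is zero. Thus $\Gamma'=\Gamma$, which proves the first statement.

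The commutant of $S_d$ and $\hbar x_1$ on $X_\hbar$ is now a flat family with fibres $A(a)$. At zero it is a projective $(\cB,A(0))$-bimodule, because $\End_K(\cB)=\cB\otimes\cB^*$. Projectivity is an open condition, so $A$ is a projective $(U_\chi(\fm),A)$-bimodule. Hence every $A$-module is free over $U_\chi(\fm)$, and $\Wh A$ is a projective right $A$-module. Since $\dim\Wh M=\dim M/\dim Z$ for every simple $M$, we have $A\simeq(\Wh A)^{\oplus\dim Z}$. Thus $\Wh A\simeq\epsilon A$ for a full idempotent $\epsilon$, and $\epsilon A\epsilon=\End_{H_d}(\epsilon X)=S$.
\end{proof}

Let $M(\mu)$ be the $T_0$-weight space of $V^{\otimes d}$ of weight $\mu\in\mathbb N^r$. The projections onto these spaces belong to $S$. By freeness, every subquotient $M$ of $X$ satisfies
\begin{equation}\label{chwh}
\ch M=\ch Z\cdot\sum_\mu\dim(\Wh M)_\mu\,t^\mu .
\end{equation}

\section{Signed permutation modules}

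In this section we lift the $H_d$-module $V^{\otimes d}$ to characteristic zero and present it by generators and relations. The purely even case over $\mathbb C$ is treated in \cite{bk1}.

Let $\cO$ be the ring of Witt vectors of $K$, let $F$ be its field of fractions, and put $c_j=2jdp$. Over $\cO$, replace $Z$ by the parabolic Verma supermodule $\tilde Z$ induced from $\sum_j(\vartheta_j+c_j)\operatorname{str}_{V_j}$. The $H_d$-module $\Wh(V_\cO^{\otimes d}\otimes\tilde Z)=V_\cO^{\otimes d}=\bigoplus M_\cO(\mu)$ reduces to $\Wh X$.

Let $v$ be a tensor product of basis vectors whose $b$-th factor lies in column $j_b$. Expand the Casimir tensor and move the elements of $\fm$ from $\tilde Z$ to $V^{\otimes d}$, using the definition of $\Wh$. This gives
\begin{equation}\label{xa}
x_av=e_av+c_{j_a}v-\sum_{b:\ j_b<j_a}(a\,b)v+\sum_{b<a}(a\,b)v,
\end{equation}
where $e_a$ denotes $e$ acting on the $a$-th factor.

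Put $Q_i(x)=\prod_{j\leq l_i}(x-c_j)$ and $\mu_{\leq i}=\mu_1+\dots+\mu_i$. Let $\varepsilon$ be the character of the Young subgroup $S_\mu$ which is trivial on $S_{\mu_i}$ for $\varepsilon_i=1$ and is the sign for $\varepsilon_i=-1$.

\begin{lm}\label{pres}
The right $H_d$-module $M_\cO(\mu)$ is generated by $v_\mu=\bigotimes_iv_{i,l_i}^{\otimes\mu_i}$, with defining relations
\[
v_\mu\sigma=\varepsilon(\sigma)v_\mu\quad(\sigma\in S_\mu),\qquad v_\mu\sigma Q_i(x_1)=0\quad(\sigma\in S_{\mu_{\leq i}},\ \mu_{\leq i}>0).
\]
\end{lm}
\begin{proof}
The supermodule $V_\cO\otimes\tilde Z$ is filtered by the supermodules induced from $V_1+\dots+V_j$, and $x_1$ acts on the $j$-th factor by $c_j$. Hence $Q_i(x_1)$ kills every tensor whose first factor lies in a column $\leq l_i$. Thus the relations hold.

Filter $M_\cO(\mu)$ by giving $v_{ij}$ degree $l_i-j$. By \eqref{xa}, $x_a$ has degree one and symbol $e_a$. Therefore
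\begin{equation}\label{gr}
\operatorname{gr}M_\cO(\mu)=\bigoplus_g v_g\,\cO[x_1,\dots,x_d]/(x_a^{l_{g(a)}}:1\leq a\leq d),
\end{equation}
where $g:\{1,\dots,d\}\to\{1,\dots,r\}$ has fibres of sizes $\mu_i$, and $v_g=\bigotimes_av_{g(a),l_{g(a)}}$. So $v_\mu$ is a generator. The symbols of our relations are defining relations for \eqref{gr}, which completes the proof.
\end{proof}

For an $l$-multipartition $\lambda$ of $d$, let $S^\lambda$ be the Specht module over $F$. It is induced from the Specht modules of the components $\lambda^{(j)}$, on which the $x_a$ act by $c_j$ plus the Jucys--Murphy elements. The \emph{content} of a node of $\lambda^{(j)}$ is $c_j$ plus its column index minus its row index. Since the $c_j$ are far apart, the $S^\lambda$ are simple, self-dual and pairwise non-isomorphic. They have seminormal bases indexed by standard tableaux, on which $x_a$ acts by the content of the node containing $a$.

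For each $j$, run through the indices $i$ with $l_i\geq j$ in increasing order. Remove from what is left of $\lambda^{(j)}$ its first row if $\varepsilon_i=1$, and its first column if $\varepsilon_i=-1$. Call the removed set the \emph{strip} $(i,j)$, and let $w_{ij}$ be its size. We call $\lambda$ a \emph{hook} if the strips exhaust it. The contents of the strips $(i,1),\dots,(i,l_i)$, taken modulo $p$, form the element $\bd(w)_i$ of \eqref{dw}.

Put $S_\cO=\End_{H_d}(V_\cO^{\otimes d})$ and $\Delta(\lambda)=V_F^{\otimes d}\otimes_{H_d}S^\lambda$.

\begin{lm}\label{weyl}
Let $\lambda$ be a hook and $\mu=|\bd(w)|$.
\begin{enumerate}
\item There are pure sublattices $M'\subset M''$ of $V_\cO^{\otimes d}$, stable under $P$ and $S_\cO$, such that $M''/M'$ is a lattice in a sum of copies of $\Delta(\lambda)$, and its top has the single $T$-weight $w$. The top of $\Delta(\lambda)$ is one-dimensional, of weight $\mu$.
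\item There is a nonzero homomorphism $M_F(\mu)\to S^\lambda$ such that $S_\mu$-invariant polynomials act on the image of $v_\mu$ by evaluating the $i$-th group of variables at the contents of the strips $(i,j)$, $j\leq l_i$.
\end{enumerate}
\end{lm}
\begin{proof}
The filtration of $V_F^{\otimes d}$ by $\sum_bj_b$ is stable under $P$ and $H_d$. By \eqref{xa}, the associated graded module is the sum of the modules induced from $V_1^{\otimes d_1}\otimes\dots\otimes V_l^{\otimes d_l}$, where the $x_a$ act by shifted Jucys--Murphy elements. By Schur--Sergeev duality it equals
\[
\bigoplus_{\lambda\text{ a hook}}\Big(\bigotimes_j\mathbb S_{\lambda^{(j)}}(V_j)\Big)\otimes S^\lambda .
\]
Here $\mathbb S_{\lambda^{(j)}}(V_j)$ is an irreducible $\mathfrak{gl}(V_j)$-supermodule, whose highest weight for our order of the rows is $(w_{ij})_i$ (\cite{cw}, \S\S 2.4, 3.2). Refine the filtration by these summands. Each $\lambda$ occurs in only one step, so all terms are sums of isotypic components for $H_d$ and are stable under $S_\cO$. Intersecting with $V_\cO^{\otimes d}$ proves (1).

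For (2), take the span of the standard tableaux in which, for every $i$, the numbers $\mu_{\leq i-1}+1,\dots,\mu_{\leq i}$ fill the strips $(i,j)$. As an $S_\mu$-module it is induced from the restriction of $\varepsilon$ to a Young subgroup. It therefore contains a nonzero vector on which $S_\mu$ acts by $\varepsilon$. The numbers up to $\mu_{\leq i}$ lie in the components $j\leq l_i$, so this vector satisfies the relations of Lemma \ref{pres}.
\end{proof}

\section{Signed quiver Schur categories}\label{s4}

In this section we construct a category of operators on symmetric polynomials. It has a Hecke version and a quiver version, which we treat together.

Let $\Lambda$ be a Noetherian domain with chosen elements $\hbar,c_1,\dots,c_l$, and let $R=\Lambda[x_1,\dots,x_d]$. We call $1,\dots,d$ \emph{boxes}.

(H) In the Hecke version, $W=S_d$, the \emph{type} of a set of boxes is its cardinality, and
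\[
\theta(a,b)=x_a-x_b,\qquad \eta(a,b)=x_a-x_b+1,\qquad \varphi_j(a)=x_a-c_j .
\]

(Q) In the quiver version, each box has a residue $i_a\in\{0,\dots,p-1\}$. The group $W$ consists of the permutations preserving residues. The type of a set of boxes is $\sum[i_a]\in\mathbb N[\ZZ/p]$, and $\alpha$ denotes the type of the set of all boxes. We put
\[
\begin{aligned}
\theta(a,b)&=x_a-x_b&&\text{if }i_b=i_a,\\
\eta(a,b)&=x_a-x_b+\delta_{i_a,p-1}\hbar&&\text{if }i_b\equiv i_a+1,\\
\varphi_j(a)&=x_a-c_j&&\text{if }i_a=0,
\end{aligned}
\]
and in all other cases these symbols equal $1$.

Let $\zeta=\eta/\theta$. When sets are used as arguments, we take the product over their elements. Let $R'$ be obtained from $R$ by inverting all $\theta(a,b)$ with $a\neq b$.

An \emph{object} $\bd$ is a sequence of \emph{strands}. Each strand has a type $\bd_s$, possibly zero, a parity, and a length in $\{1,\dots,l\}$. The types add up to the type of the set of all boxes, and the lengths weakly increase. An object is \emph{principal} if it has $r$ strands, with the parities and lengths of the rows of $V$. Principal objects are thus weights $\mu$ in case (H), and $r$-tuples with sum $\alpha$ in case (Q).

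A \emph{marking} of $\bd$ is a function $f$ on the boxes such that $f^{-1}(s)$ has type $\bd_s$. Let $l_f(a)$ be the length of the strand $f(a)$. Write $a\prec_fb$ if $f(a)<f(b)$, or if $f(a)=f(b)$ and this strand is even. For markings $f$ of $\bd$ and $g$ of $\be$, put
\[
E(g,f)=\prod_{a\prec_gb,\ a\not\prec_fb}\eta(a,b)\prod_{l_f(a)<j\leq l_g(a)}\varphi_j(a),\qquad
D(g,f)=\prod_{\substack{g(a)\leq g(b)\\ f(a)>f(b)}}\theta(a,b),
\]
and $\rho(g,f)=E(g,f)/D(g,f)$.

Let $R(\bd)$ be the ring of $W$-equivariant families $(\gamma_f)$ of elements of $R$, indexed by the markings of $\bd$. It is isomorphic to $R^{W_f}$, where $W_f$ is the stabilizer of $f$. Every $R^W$-linear map $z:R(\bd)\to R(\be)$ is given by a unique $W$-equivariant matrix $(z_{gf})$ over $R'$. Define
\[
\cS(\bd,\be)=\{z\in\Hom_{R^W}(R(\bd),R(\be))\mid z_{gf}\in E(g,f)R'\text{ for all }g,f\}.
\]
Since $E(g,f)$ divides $E(g,h)E(h,f)$, this is a category. Let $\cS^{pr}$ be the algebra of all morphisms between principal objects.

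The \emph{blocks} of a pair $(g,f)$ are the sets $B_{st}=g^{-1}(s)\cap f^{-1}(t)$. Their types determine the $W$-orbit of the pair. Let $n_{st}(g,f)$ be the type of $\{a\mid g(a)\leq s,\ f(a)\leq t\}$. The Bruhat order on orbits is given by $(g',f')\leq(g,f)$ if $n_{st}(g',f')\geq n_{st}(g,f)$ for all $s,t$. The \emph{support} of $z$ is the set of orbits on which its entries are nonzero. Put $W_{g,f}=W_g\cap W_f$.

\begin{lm}\label{lead}
If $(g,f)$ is maximal in the support of $z\in\cS(\bd,\be)$, then $z_{gf}\in\rho(g,f)R^{W_{g,f}}$.
\end{lm}
\begin{proof}
The $R$-module $\Hom_{R^W}(R(\bd),R)$ has a basis of divided difference operators, indexed by shortest coset representatives. This basis is triangular for the Bruhat order, and its leading coefficients are, up to sign, the inverses of the products of inversions. Choose the pair in its orbit so that $g$ is increasing on the boxes of each residue and $f$ is maximal in its $W_g$-orbit. The product of the inversions of $f$ is then $\pm D(g,f)$, so $D(g,f)z_{gf}\in R$. No nonconstant $\theta(a,b)$ divides $E(g,f)$, and these elements are prime. Hence $z_{gf}/\rho(g,f)\in R$. It is invariant by equivariance.
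\end{proof}

We use the following \emph{elementary morphisms}.
\begin{enumerate}
\item Multiplication by an element of $R(\bd)$.
\item Merging adjacent strands, splitting a strand, or changing parities and lengths. The entry is $\rho(g,f)$ if $g$ is obtained from $f$ by this operation, and is zero otherwise.
\item Crossing adjacent strands $s,s+1$ of equal length and opposite parity. The entry is $E(g,f)/\theta(f^{-1}(s+1),f^{-1}(s))$ if $f$ and $g$ agree outside these two strands, and is zero otherwise.
\end{enumerate}
They preserve polynomials, by the usual formula for integration over a partial flag variety, so they belong to $\cS$. Strands of equal length and parity are crossed by merging and then splitting them. For either kind of crossing, the entry at a pair $(g,f)$ that interchanges the two strands is $\rho(g,f)$.

\begin{pr}\label{basis}
For every $(g,f)$ and $\gamma\in R^{W_{g,f}}$ there is a product $z(g,f,\gamma)$ of elementary morphisms, supported on orbits $\leq(g,f)$, whose $(g,f)$-entry is $\gamma\rho(g,f)$. The number of factors, and the numbers of strands in them, are bounded in terms of $l$ and the numbers of strands of $\bd$ and $\be$. These products span $\cS(\bd,\be)$, and $\cS$ commutes with change of the domain $\Lambda$.
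\end{pr}
\begin{proof}
Split each strand $t$ of $\bd$ into the blocks $B_{st}$, ordered by $s$. Multiply by $\gamma$, and give each block the parity of its target strand. Insert $l$ markers into the sequence of blocks, so that the length of a block is the number of markers to its left. Do the same for the target sequence, in which the blocks are ordered first by $s$ and then by $t$. Pass from one sequence to the other by a shortest chain of adjacent transpositions. A transposition of two blocks is a crossing, and a transposition of a block and a marker changes a length. Finally, merge the blocks into the strands of $\be$.

No two blocks cross twice, so we have a reduced factorization of the shortest element of the double coset. The composite of the corresponding correspondences of partial flag varieties maps onto the closure of the orbit of $(g,f)$, and is one-to-one over this orbit. This proves the claim about the support and shows that only one chain of markings contributes to the $(g,f)$-entry. Each factor of $\rho$ records a condition of the form $a\prec_fb$, $f(a)\leq f(b)$ or $j\leq l_f(a)$ which turns from false to true. Along our chain every such condition changes at most once. Hence the entries multiply to $\gamma\rho(g,f)$.

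By Lemma \ref{lead} and induction on the support, these products span. More precisely, $\cS(\bd,\be)$ has a filtration with factors $R^{W_{g,f}}$, which gives the last statement.
\end{proof}

For principal objects, write $\bh\geq\bd$ if $\bh_1+\dots+\bh_s\geq\bd_1+\dots+\bd_s$ for all $s$.

\begin{lm}\label{tri}
If $\bd,\be$ are principal, then $\cS(\bd,\be)$ is spanned by morphisms that factor through principal objects $\bh\geq\bd,\be$. Modulo morphisms that factor through objects $\bh>\bd$, the algebra $\cS(\bd,\bd)$ is a quotient of $R(\bd)$.
\end{lm}
\begin{proof}
Given $(g,f)$, put $h=\min(g,f)$. It marks a principal object $\bh\geq\bd,\be$. If $\bd=\be$ and $g\neq f$, then $\bh>\bd$. If one of the above conditions has the same truth value for $f$ and $g$, then it has this value for $h$. Hence $\rho(g,h)\rho(h,f)=\rho(g,f)$. Moreover, $R^{W_{g,h}}$ and $R^{W_{h,f}}$ generate $R^{W_{g,f}}$.

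Consider $z(g,h,\gamma'')z(h,f,\gamma')$, and let a chain $g',h',f'$ contribute to its matrix. The support conditions give $h'\leq\min(g',f')$. Thus $n_{ss}(g',f')\geq n_{ss}(g,f)$, with equality for all $s$ only if $h'=\min(g',f')$. In the latter case $n_{st}(g',f')\geq n_{st}(g,f)$ for all $s,t$. This follows from the identity
\[
n_{st}(h,f)=\bd_1+\dots+\bd_s+n_{st}(g,f)-n_{ss}(g,f)\qquad(s<t)
\]
and its analogue for $(g,h)$. So the $(g,f)$-entry of the product is $\gamma'\gamma''\rho(g,f)$, and at every other orbit in its support the pair $(\sum_s|n_{ss}|,\sum_{s,t}|n_{st}|)$ is lexicographically larger. An orbit minimizing this pair in the support of any morphism is Bruhat maximal there. Lemma \ref{lead} and descending induction finish the proof.
\end{proof}

For a set $B$ of boxes, let $\delta(B)=\prod_{a<b\text{ in }B}\theta(a,b)$. Let $\delta_f$ be the product of $\delta(f^{-1}(s))$ over the odd strands $s$. The \emph{normalized entries} of $z$ are $\tilde z_{gf}=\delta_gz_{gf}/\delta_f$, and $\tilde\rho$ is defined in the same way. A block is \emph{mixed} if its source and target strands have opposite parities.

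\begin{lm}\label{norm}
Up to sign, $\tilde\rho(g,f)$ is the product of the following factors:
\begin{enumerate}
\item $\varphi_j(a)$ for $l_f(a)<j\leq l_g(a)$;
\item one of $1$, $\zeta(B,B')$, $\zeta(B',B)$ for every pair of distinct blocks $B,B'$;
\item for every mixed block $B$, the factor $\delta(B)$ if its source is even, and $\eta(B,B)/\delta(B)$ if its source is odd.
\end{enumerate}
A nonzero normalized entry of a crossing of type \textup{(3)} is $\tilde\rho(g,f)/\theta(B_{s+1,s+1},B_{ss})$, and these two blocks are mixed.
\end{lm}
\begin{proof}
Let $a,b$ lie in distinct blocks. If $f(a)<f(b)$, they contribute $\zeta(b,a)$ when $b\prec_ga$, and $\pm1$ otherwise. If $f(a)=f(b)$ and $g(a)<g(b)$, they contribute $1$ for an even source and $\pm\zeta(a,b)$ for an odd source. The remaining assertions are immediate from the definitions.
\end{proof}

\begin{lm}\label{compare}
Let $\Lambda=\cO$ or $K$, with $\hbar=p$ and $c_j=2jdp$. Complete the Hecke version of $\cS$ at the maximal ideal of $R^{S_d}$ defined by $p=0$, $x_a=i_a$. Complete the quiver version at the maximal ideal of $R^W$ defined by $p=0$, $x_a=0$. The substitution $x_a\mapsto x_a+i_a$ identifies the two completions, an object $\mu$ becoming the sum of the objects $\bd$ with $|\bd|=\mu$.
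\end{lm}
\begin{proof}
The space $\cS(\mu,\nu)$ is the kernel of a map from $\Hom_{R^W}(R(\mu),R(\nu))$ to $\bigoplus R'/E(g,f)R'$, so it commutes with completion. The completed polynomial ring is a product of power series rings, permuted transitively by $S_d$ with stabilizer the group $W$ of (Q). Hence $S_d$-equivariant matrices over the product are the same as $W$-equivariant matrices over one factor. There the elements $\theta,\eta,\varphi_j$ of the two versions agree up to units.
\end{proof}

\section{Canonical bases}\label{s5}

In this section we realize the quiver version of $\cS$ geometrically and define the polynomials $P_{\bd,\be}$.

Let $U=\bigoplus_{i\in\ZZ/p}U_i$ be a complex vector space of graded dimension $\alpha$, and let $G_\alpha=\prod GL(U_i)$. Let $\mathcal N$ be the space of tuples $(x,\xi_1,\dots,\xi_l)$, where $x\in\bigoplus_i\Hom(U_{i+1},U_i)$ and $\xi_j\in U_0^*$. For an object $\bd$, let $\mathcal Y_\bd$ be the variety of points of $\mathcal N$ together with a graded flag $0=F_0\subseteq F_1\subseteq\dots$ of type $\bd$, such that
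\begin{itemize}
\item $xF_s\subseteq F_s$ if the strand $s$ is even, and $xF_s\subseteq F_{s-1}$ if it is odd;
\item $\xi_j(F_s)=0$ if $j$ exceeds the length of the strand $s$.
\end{itemize}
This is a vector bundle over a partial flag variety, and it is projective over $\mathcal N$. For a field $\mathbb F$, let $\cL_\bd$ be the direct image of $\mathbb F_{\mathcal Y_\bd}[\dim\mathcal Y_\bd]$ in the $G_\alpha$-equivariant derived category of $\mathcal N$. Let $\cS_{\mathbb F}$ denote the quiver version of $\cS$ with $\Lambda=\mathbb F$ and $\hbar=c_j=0$.

\begin{pr}\label{geom}
There are isomorphisms $\Ext^\bullet_{G_\alpha}(\cL_\bd,\cL_\be)\simeq\cS_{\mathbb F}(\bd,\be)$ compatible with composition. The Poincar\'e series of this space is
\begin{equation}\label{form}
(\bd,\be)=\sum_{(g,f)}q^{\deg\rho(g,f)+\deg\rho(f,g)}\prod_{s,t,i}\ \prod_{k=1}^{b_{sti}}\frac1{1-q^{2k}} .
\end{equation}
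Here the sum is over $W$-orbits, $b_{sti}$ counts the boxes of residue $i$ in $B_{st}$, and $\deg x_a=1$.
\end{pr}
\begin{proof}
The left side is the equivariant Borel--Moore homology of $\mathcal Y_\be\times_{\mathcal N}\mathcal Y_\bd$. It acts by convolution from $H^\bullet_{G_\alpha}(\mathcal Y_\bd)=R(\bd)$ to $R(\be)$ (cf. \cite{cg}, \S 8.6). Stratify the fibre product by the relative position of the two flags. The stratum of $(g,f)$ is a vector bundle over a homogeneous space, with equivariant cohomology $R^{W_{g,f}}$. All these groups are even, so they are the factors of a filtration of the homology. Counting dimensions of the strata gives \eqref{form}.

The torus fixed points of $\mathcal Y_\bd$ are the markings. Up to sign, the weights of the fibre at $f$ are the nonconstant $\eta(a,b)$ with $a\prec_fb$ and $\varphi_j(a)$ with $j\leq l_f(a)$. By the localization formula, a class on the closure of the stratum of $(g,f)$ which restricts to $\gamma$ has $(g,f)$-entry $\pm\gamma\rho(g,f)$. Hence the action is faithful, and its image satisfies Lemma \ref{lead}.

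The image contains the elementary morphisms. Those of type (2) come from closed strata. For type (3), take all pairs of flags which agree outside step $s$. On $F_{s+1}/F_{s-1}$, one flag requires $x$ to have its image in a given subspace, and the other requires $x$ to kill a given subspace. So the fibre product is a vector bundle over this smooth variety, and its fundamental class has the required matrix up to sign. Proposition \ref{basis} and induction on the support show that the image is $\cS_{\mathbb F}(\bd,\be)$.
\end{proof}

By Lemma \ref{tri}, the algebra $\cS_{\mathbb F}(\bd,\bd)$ modulo higher principal objects is a graded quotient of a polynomial ring. Thus all indecomposable summands of $\cL_\bd$, with at most one exception, occur up to shift in some $\cL_\bh$ with $\bh>\bd$. If there is an exception, we denote it by $\cE_\bd$ and call $\bd$ \emph{leading}. It occurs once, and its endomorphism ring has residue field $\mathbb F$. The first part of Lemma \ref{tri} shows that the $\cE_\bd$ are distinct up to shift.

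Let $m^{\mathbb F}(\bd,\be)$ be the total multiplicity of shifts of $\cE_\be$ in $\cL_\bd$. By the Krull--Schmidt theorem, the simple $\cS^{pr}_{\mathbb F}$-modules killed by the augmentation ideal of $R^W$ are indexed by the leading objects $\be$. They are absolutely simple, and the module $D^{\mathbb F}_\be$ indexed by $\be$ satisfies
\begin{equation}\label{mult}
\dim D_\be^{\mathbb F}(\bd)=m^{\mathbb F}(\bd,\be).
\end{equation}
The object $\be$ is the largest one on which this module does not vanish.

Now let $\mathbb F=\QQ$. By the decomposition theorem and the relative hard Lefschetz theorem (\cite{bbd,belu}), the $\cE_\be$ are simple perverse sheaves, and the graded multiplicity $P_{\bd,\be}(q)$ of $\cE_\be$ in $\cL_\bd$ is invariant under $q\mapsto q^{-1}$. We have $m^\QQ(\bd,\be)=P_{\bd,\be}(1)$.

These polynomials can be found without geometry. Extend \eqref{form} bilinearly to the free $\ZZ[q^{\pm1}]$-module on the principal objects, and list these objects so that larger ones come first.

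\begin{pr}\label{alg}
The following recursion computes the leading objects over $\QQ$ and all $P_{\bd,\be}$. Assume that vectors $b_\be$ have been defined for the leading objects $\be$ preceding $\bd$. Then the $P_{\bd,\be}$ are the unique Laurent polynomials, invariant under $q\mapsto q^{-1}$, such that
\[
b=\bd-\sum_\be P_{\bd,\be}\,b_\be\qquad\text{satisfies}\qquad(b,b_\be)\in q\ZZ[[q]]\text{ for all these }\be .
\]
The object $\bd$ is leading if and only if $(b,b)\neq0$. In that case $b_\bd=b$ and $P_{\bd,\bd}=1$.
\end{pr}
\begin{proof}
Inductively, $b_\be$ represents $\cE_\be$. Perversity gives $(b_\be,b_{\be'})\in\delta_{\be\be'}+q\ZZ[[q]]$. With the true multiplicities, $b$ represents $\cE_\bd$ or zero, so it has the stated properties. Two different solutions would differ by a vector whose coefficients have lowest degree at most $0$. Its pairing with some $b_\be$ would then not lie in $q\ZZ[[q]]$.
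\end{proof}

\section{Characters of equivariant supermodules}

In this section $p$ is any odd prime. We show that $S$ is a quotient of $\cS^{pr}$, working in the Hecke version over $\cO$ or $K$.

Let $\omega$ consist of $d$ even strands of size one and length $l$. The crossing of its strands $a,a+1$ is $1+s_a$, where
\[
s_a=\sigma_a-(x_a-x_{a+1})^{-1}(1-\sigma_a)
\]
and $\sigma_a$ interchanges two variables. This is the polynomial representation of $H_d$, so $\cS(\omega,\omega)=H_d$ by Proposition \ref{basis}. For principal $\mu$, let $\pi_\mu:\omega\to\mu$ and $\iota_\mu:\mu\to\omega$ be the merge and the split, including the changes of parity and length. For shortest coset representatives $\sigma\in S_d\subset H_d$, the morphisms $\pi_\mu\sigma$ and $\sigma^{-1}\iota_\mu$ have leading entries $\rho$, as in Proposition \ref{basis}. Hence
\begin{equation}\label{cyc}
\cS(\omega,\mu)=\pi_\mu H_d,\qquad\cS(\mu,\omega)=H_d\,\iota_\mu .
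\end{equation}
A computation with two strands gives $\pi_\mu\sigma=\varepsilon(\sigma)\pi_\mu$ for $\sigma\in S_\mu$.

Filter morphisms by the degrees of their normalized entries as rational functions, and call the part of highest degree the \emph{symbol}. The symbol of $\zeta(a,b)$ is $1$, and that of $s_a$ is $\sigma_a$. By Lemma \ref{norm}, the nonzero normalized entries of $\pi_\mu$ have symbol $\pm1$.

\begin{lm}\label{act}
Over $\cO$, the formula $\pi_\mu h\mapsto v_\mu h$ defines a surjection $\cS(\omega,\mu)\to M_\cO(\mu)$. Composition induces a homomorphism $\cS^{pr}\to S_\cO$.
\end{lm}
\begin{proof}
We have $\iota_\mu\pi_\mu=u_\mu y_\mu$, where
\[
u_\mu=\prod_i\ \prod_{\mu_{\leq i-1}<a\leq\mu_{\leq i}}\ \prod_{j>l_i}(x_a-c_j)
\]
and $y_\mu$ is the same composite with all lengths equal to $l$. The element $y_\mu$ has degree zero, is supported on $S_\mu$, and has coefficients $\pm1$. Hence $y_\mu=\pm\sum_{\sigma\in S_\mu}\varepsilon(\sigma)\sigma$.

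The polynomial $u_\mu$ has the factor $\prod_{a\leq\mu_{\leq i}}\prod_{j>l_i}(x_a-c_j)$, which commutes with $S_\mu$ and $S_{\mu_{\leq i}}$. Therefore the image of $u_\mu y_\mu$ in $\bar H=H_d/(Q_r(x_1))$ satisfies the relations of Lemma \ref{pres}. By the basis theorem for cyclotomic quotients (\cite{kl}, \S 7.5), $\operatorname{gr}\bar H=\cO[x_1,\dots,x_d]/(x_a^l)\rtimes S_d$. Comparison with \eqref{gr} shows that the resulting map $M_\cO(\mu)\to u_\mu y_\mu\bar H$ is an isomorphism.

Thus the required surjection exists, and its kernel consists of those $y$ for which $\iota_\mu y$ vanishes in $\bar H$. For $z\in\cS(\mu,\nu)$ we have $\iota_\nu z\in H_d\iota_\mu$ by \eqref{cyc}. So $z$ respects these kernels.
\end{proof}

\begin{pr}\label{onto}
Over $K$, the induced homomorphism $\cS^{pr}\to S$ is surjective.
\end{pr}
\begin{proof}
Let $f$ be the increasing marking of $\mu$. Let $z\in\cS(\mu,\nu)$ have degree at most $k$. Write $z\pi_\mu=\sum_\sigma\pi_\nu\sigma h_\sigma$ with polynomials $h_\sigma$ and shortest coset representatives $\sigma$. Comparing symbols, we see that $z(v_\mu)$ has degree at most $k$ and that its part of degree $k$ in \eqref{gr} is
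\[
\sum_g\pm v_g\cdot(\text{the part of degree $k$ of }\tilde z_{gf}).
\]

Take $z=z(g,f,\gamma)$ with $\gamma$ homogeneous. No entry of an elementary morphism has larger degree than its leading entry. For type (3) this holds because $E(g,f)$ has at most as many factors as the denominator. Hence $z$ has degree $\deg(\gamma\tilde\rho(g,f))$. By Lemma \ref{norm}, the coefficient of $v_g$ in the above sum is
\begin{equation}\label{symbol}
\pm\gamma\prod_ax_a^{\max(l_{g(a)}-l_{f(a)},0)}\prod_{B\text{ mixed}}\delta(B),
\end{equation}
and all other orbits which occur are smaller than $(g,f)$.

Now let $\psi:M(\mu)\to M(\nu)$ be a nonzero homomorphism, and let $\sum v_g\psi_g$ be the symbol of $\psi(v_\mu)$. By Lemma \ref{pres}, $S_\mu$ acts on this symbol by $\varepsilon$, and $x_a^{l_{f(a)}}$ kills it. So $\psi_g$ is divisible by the monomial in \eqref{symbol}. It is antisymmetric in the mixed blocks of $(g,f)$ and symmetric in the other blocks. Since $p\neq2$, it has the form \eqref{symbol}. Choose a maximal orbit with $\psi_g\neq0$ and subtract the corresponding $z(g,f,\gamma)$. Induction on the degree and on the orbit finishes the proof.
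\end{proof}

\begin{theorem}\label{allp}
Let $p>2$, and let $\lambda$ be a hook with strips of sizes $w_{ij}$. Then $\bd(w)$ is leading over $K$, and $D^K_{\bd(w)}$ is a composition factor of the reduction of $\Delta(\lambda)$. There is a simple equivariant supermodule $\mathbb L(\lambda)$, whose top is that of $Z_\chi(w+\kappa)$, such that
\[
\ch\mathbb L(\lambda)=\ch Z\cdot\sum_\bd m^K(\bd,\bd(w))\,t^{|\bd|}.
\]
\end{theorem}
\begin{proof}
Take $M',M''$ from Lemma \ref{weyl}, and let $M$ be the reduction of $M''/M'$. By Proposition \ref{onto}, $M$ is an $S$-subquotient of $V^{\otimes d}$. It is the image under $\Wh$ of the subquotient $\Ind(M\otimes K_\vartheta)$ of $X$.

Let $D$ be the composition factor of the reduction of $\Delta(\lambda)$ which contains its one-dimensional top. It is a simple $S$-module, hence a simple $\cS^{pr}$-module. By Lemma \ref{compare} we may regard it as a simple module over the quiver version. By Lemma \ref{weyl}(2), its top lies over $\bd(w)$. Hence $D=D^K_{\bd(w)}$.

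Let $\mathbb L(\lambda)$ be the simple $A$-module with $\Wh\mathbb L(\lambda)=D$. Its character is given by \eqref{chwh} and \eqref{mult}. Its top is a subquotient of the top of $\Ind(M\otimes K_\vartheta)$ and has dimension $\dim U_\chi(\fm\cap\fl)$. Lemma \ref{top} identifies it.
\end{proof}

\section{Uniformity in the characteristic}

Our next aim is to replace $m^K$ by $m^\QQ$. Fix $m,n$ and a positive integer $k$, and consider hooks $\lambda$ with $|\lambda|\leq kp$. In this section \emph{bounded} means bounded in terms of $m,n,k$. A \emph{finite list} is a finite set depending only on $m,n,k$, and not on $p$.

Use the nodes of $\lambda$ as boxes. The boxes of the strip $(i,j)$, in their natural order, receive the integers $n_a=s_{ij},s_{ij}+\varepsilon_i,\dots$, and $i_a$ is the residue of $n_a$. Consider the quiver version of $\cS$ over the polynomial ring
\[
\Lambda=\ZZ[\hbar,\ c_j,\ u_{ij}],
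\]
with one variable $u_{ij}$ for each strip. Evaluate all matrices at the point
\begin{equation}\label{point}
x_a=u_{ij}+\lfloor n_a/p\rfloor\hbar\qquad(a\text{ in the strip }(i,j)).
\end{equation}
This is possible because no $\theta(a,b)$ with $a\neq b$ vanishes there.

Call $(a,b)$ a \emph{link} if $a,b$ lie in one strip and $n_b=n_a+1$. Then $\eta(a,b)$ vanishes at \eqref{point}. Consequently, an evaluated entry $z_{gf}$ can be nonzero only if every link with $a\prec_gb$ also has $a\prec_fb$. Call a marking $f$ \emph{admissible} if the links with $a\prec_fb$ are exactly those in the horizontal strips, which are the strips with $\varepsilon_i=1$. By the preceding observation, the submatrices indexed by admissible markings define an $\cS$-module $I$ over the field of fractions of $\Lambda$.

Explicitly, $f$ is admissible when it weakly increases along every strip, every odd strand contains at most one box of each horizontal strip, and every even strand contains at most one box of each vertical strip.

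\begin{lm}\label{finite}
For objects with a bounded number of strands, $\dim I(\bd)$ is bounded. For principal $\bd,\be$, the set of normalized matrices by which $\cS(\bd,\be)$ acts on $I$ belongs to a finite list of finitely generated $\Lambda$-modules of matrices.
\end{lm}
\begin{proof}
We choose an admissible marking one strand at a time. Suppose the next strand $s$ is even; the odd case is symmetric. There are at most $2^{m+n}$ choices for its boxes in the vertical strips. The rest of the strand is a union of intervals in the horizontal strips, with known starting points and known total type. Subtracting from this type its shift by one determines the multiset of residues of the endpoints. Each strip has at most $k$ boxes of any residue, so a bounded number of choices remains. This proves the first statement.

Call an expression \emph{small} if it is zero or, up to sign, a product of a bounded number of linear forms in $\hbar,c_j,u_{ij}$ with bounded integer coefficients, and of their inverses. Small expressions form a finite list. We claim that the factors in Lemma \ref{norm} are small for admissible $f$ and $g$.

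Each residue occurs a bounded number of times, so the product of the $\varphi_j(a)$ is small. A mixed block meets every strip in at most one box, so the factors coming from mixed blocks are small. Every block is a union of at most $m+n$ intervals. It remains to consider $\zeta(B,B')$ for disjoint intervals $B,B'$, lying in strips with variables $u,u'$. For $y\in\ZZ$, put $\psi(y)=u-u'+y\hbar/p$ if $p$ divides $y$, and $\psi(y)=1$ otherwise. Then
\[
\zeta(a,b)=\frac{\psi(n_a-n_b+1)}{\psi(n_a-n_b)}.
\]
If the integers $n_a$, $a\in B$, run from $y_0$ to $y_1$, the product telescopes:
\[
\zeta(B,B')=\prod_{b\in B'}\frac{\psi(y_1+1-n_b)}{\psi(y_0-n_b)} .
\]
At most $2k$ of these values of $\psi$ differ from $1$. This proves the claim.

Thus the normalized matrices of elementary morphisms of types (2) and (3) belong to a finite list. The ring $R(\bd)$ is generated by the elementary symmetric polynomials in the boxes of one residue and one strand. These act by diagonal matrices over $\Lambda$ from a finite list. Hence the image of $R(\bd)$ belongs to a finite list of $\Lambda$-algebras of diagonal matrices, each finitely generated as a module. By Proposition \ref{basis}, the image of $\cS(\bd,\be)$ is a sum of products of bounded length of these matrices and algebras. There are finitely many such products, and therefore finitely many such sums.
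\end{proof}

Let $\mathcal A$ be the quotient of $\cS^{pr}$ by the annihilator of $I$ and by all the variables of $\Lambda$. It is a finitely generated abelian group. The augmentation ideal of $\ZZ[x_1,\dots,x_d]^W$ maps to zero in $\mathcal A$.

\begin{lm}\label{factor}
The module $D^K_{\bd(w)}$ is an $\mathcal A\otimes K$-module.
\end{lm}
\begin{proof}
Map $\Lambda$ to $\cO[[u]]=\cO[[u_{ij}]]$ by $\hbar\mapsto p$, $c_j\mapsto2jdp$ and $u_{ij}\mapsto2jdp+u_{ij}$. No denominator vanishes, so $I$ specializes to a module over the field of fractions $F'$ of $\cO[[u]]$. By Lemma \ref{compare} it is also a module over the Hecke version, evaluated at the point where $x_a$ is the content of $a$ plus $u_{ij}$.

Let $J$ be the $H_d$-module over $F[u]$ induced from the one-dimensional modules of the strips with these eigenvalues. Horizontal strips carry the trivial representation and vertical strips the sign representation. Since the $u_{ij}$ are independent, $J_{F'}$ is simple. The admissible markings of $\omega$ are the shuffles of the strips, so $\dim I(\omega)=\dim J_{F'}$. The marking that lists the strips consecutively spans a copy of the inducing module. Hence $I(\omega)\simeq J_{F'}$.

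The endomorphism $\pi_\mu\iota_\mu=\pm|S_\mu|u_\mu$ is invertible at our point. Thus every principal object becomes a summand of $\omega$, and
\[
I(\mu)\simeq\cS(\omega,\mu)\otimes_{H_d}J_{F'}
\]
naturally in $\mu$. Over $F$ the $H_d$-module $\cS(\omega,\mu)$ is projective, being induced from a character of $S_\mu$. So $\cS(\omega,\mu)\otimes_{H_d}J$ is torsion-free over $F[u]$. It follows that the annihilator of $I$ kills $\bigoplus_\mu\cS(\omega,\mu)\otimes_{H_d}J|_{u=0}$.

The standard tableau obtained by filling the strips one after another shows that $S^\lambda$ is a quotient of $J|_{u=0}$. By Lemma \ref{act}, the annihilator of $I$ therefore kills $\Delta(\lambda)$. Hence it kills the composition factors of its reduction, among which is $D^K_{\bd(w)}$. All the variables of $\Lambda$ act on this reduction by zero.
\end{proof}

\begin{theorem}\label{large}
For all $m,n,k$ there is $p_1$ with the following property. If $p\geq p_1$ and $\lambda$ is a hook with $|\lambda|\leq kp$, then $\bd(w)$ is leading over $\QQ$ and
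\[
\ch\mathbb L(\lambda)=\ch Z\cdot\sum_\bd P_{\bd,\bd(w)}(1)\,t^{|\bd|}.
\]
\end{theorem}
\begin{proof}
Let $\epsilon$ be the sum of the identity morphisms of one or two principal objects. By Lemma \ref{finite}, the rings $\epsilon\mathcal A\epsilon$ belong to a finite list of rings which are finitely generated over $\ZZ$. Such a ring has finitely many absolutely simple modules over $\QQ$, and it maps with finite cokernel to the endomorphism ring of a lattice in each of them. So we can choose $p_1$ such that, for $p\geq p_1$, no ring in the list has $p$-torsion and all these modules remain absolutely simple modulo $p$.

Then $\mathcal A$ has no $p$-torsion. By Lemma \ref{factor}, $D^K_{\bd(w)}$ is a composition factor of the reduction of a simple $\mathcal A\otimes\QQ$-module. The latter has the form $D^\QQ_\be$.

Suppose that this reduction has two composition factors. For each of them choose an object on which it does not vanish, and let $\epsilon$ be the corresponding idempotent. Then $\epsilon D^\QQ_\be$ is an absolutely simple $\epsilon\mathcal A\epsilon\otimes\QQ$-module with reducible reduction, contrary to the choice of $p_1$.

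Thus $D^\QQ_\be$ reduces to $D^K_{\bd(w)}$. Comparing the largest objects on which they do not vanish gives $\be=\bd(w)$. Now apply \eqref{mult} and Theorem \ref{allp}.
\end{proof}

\begin{rem}\rm
As an illustration, let $m=n=1$, $\varepsilon_1=1$ and $w_{11}+w_{21}=p$, with $w_{11}>0$. The module $\Delta(\lambda)$ is two-dimensional and lies over two objects. All $U_i$ are lines, and the two varieties $\mathcal Y_\bd$ are distinct linear subspaces of $\mathcal N$. Both complexes $\cL_\bd$ are simple, so $\dim\mathbb L(\lambda)=1$. This is the familiar dimension of an atypical irreducible $\mathfrak{gl}(1|1)$-supermodule.
\end{rem}

\section{Irreducible supermodules over $\mathfrak{gl}(m|n)$}

It remains to remove the Frobenius twist from $\mathbb L(\lambda)$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $k=4(m+n)^5$. Let $p_0$ exceed $k+m+n$ and the number $p_1$ from Theorem \ref{large}. If $w$ satisfies \eqref{box}, then $w_{ij}\geq r$ and $w_{ij}-w_{i+1,j}\geq2Np\geq r$. Hence the $w_{ij}$ are the sizes of the strips of a hook $\lambda$, and $|\lambda|\leq kp$.

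Write $\mathbb L(\lambda)=L\otimes Y^{(1)}$ as in Lemma \ref{cliff}, and let $\beta$ be the highest weight of $Y$. By Theorem \ref{allp}, $\mathbb L(\lambda)$ contains a $\fb$-eigenvector of weight $w+\kappa$ in its top. Thus $L$ is isomorphic to $L_\chi(w+\kappa)$ up to a shift of the grading, and
\[
\ch L_\chi(w+\kappa)=t^{p\beta}\ch L .
\]
By Proposition \ref{dc}, $L$ is free over $U_\chi(\fm)$. So $\ch L=\ch Z\cdot\Phi$, where $\Phi$ is a Laurent polynomial with nonnegative coefficients. It is invariant under the Weyl group of $C$, because $L$ and $Z$ are $C$-modules. By \eqref{spread}, the depths of its monomials differ by less than $Np$. Theorem \ref{large} gives
\begin{equation}\label{last}
\Phi\cdot\ch Y^{(1)}=\sum_\bd P_{\bd,\bd(w)}(1)\,t^{|\bd|}.
\end{equation}

Let $t^\nu$ be the top monomial of $\Phi$, so that $\nu+p\beta=|\bd(w)|$. Let $i<i'$ with $i\sim i'$. Invariance of $\Phi$ implies $0\leq\nu_i-\nu_{i'}<Np$. The corresponding difference for $|\bd(w)|$ lies between $2Np$ and $kp$. Therefore
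\[
N<\beta_i-\beta_{i'}\leq k .
\]
Since $p>k+m+n$, the weight $\beta$ lies in the lowest alcove, and $\ch Y$ is given by Weyl's formula (\cite{rag}, II.5.6 and II.5.10). Hence
\[
\prod_{i<i',\ i\sim i'}(1-t_i^{-p}t_{i'}^p)\cdot\ch Y^{(1)}=t^{p\beta}+\dots,
\]
where the depth of every omitted monomial exceeds that of $t^{p\beta}$ by more than $Np$. Multiply \eqref{last} by this product over $i\sim i'$, and retain the monomials whose depth exceeds that of $t^{|\bd(w)|}$ by less than $Np$. On the left exactly $t^{p\beta}\Phi$ remains. Multiplication by $\ch Z$ gives the asserted formula.
\end{proof}

Setting all $t_i=1$ and using the reduction of Section \ref{s1}, we obtain the dimension of every irreducible $\mathfrak{gl}(m|n)$-supermodule for large $p$. Two questions left open here are an explicit bound for $p_0$ and the analogous formula for orthosymplectic Lie superalgebras with nonzero $p$-character.

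\end{document}
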